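\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\numberwithin{equation}{section}

\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\g}{\mathfrak g}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Alb}{Alb}

\begin{document}

\title{Complex geometry of compact Gromov elliptic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A complex manifold is elliptic in the sense of Gromov if it has a
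dominating holomorphic spray. Elliptic manifolds are Oka, and
Gromov asked whether the converse holds. It is known to hold for
Stein manifolds and for projective manifolds, and to fail for some
open manifolds.

We show that it fails for compact manifolds, and find the
obstruction. On a compact elliptic or subelliptic manifold, the
general fibres of the algebraic reduction are swept out by a local
system of holomorphic vector fields defined on the whole manifold.
We deduce that a compact K\"ahler manifold with finite fundamental
group is elliptic if and only if it is projective and Oka, and
that every elliptic compact K\"ahler manifold is, up to a finite
covering and a modification, projective over a torus. There are
compact K\"ahler Oka manifolds which are not elliptic in every
dimension $\ge2$, and simply connected non-K\"ahler ones in every
dimension~$\ge3$.
\end{abstract}

\maketitle

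\tableofcontents

\section{Introduction}

\subsection{Oka manifolds and sprays}
A complex manifold $X$ is called \emph{Oka} if every holomorphic
map to $X$ from a neighbourhood of a compact convex set
$K\subset\C^m$ is a uniform limit on $K$ of entire maps
$\C^m\to X$. This is equivalent to the Oka principle, with
approximation and interpolation, for maps from Stein manifolds
to~$X$; see~\cite{Fo17}.

The classical source of Oka manifolds is a geometric condition due
to Gromov~\cite{Gr89}. A \emph{spray} on $X$ is a holomorphic
vector bundle $E\to X$ with a holomorphic map $s\colon E\to X$
which is the identity on the zero section. The manifold is
\emph{elliptic} if it has a spray whose restriction to each fibre
$E_x$ is a submersion at the origin. For example, the action of a
complex Lie group on a homogeneous manifold gives the spray
$s(x,v)=\exp(v)x$. Forstneri\v c~\cite{Fo02} introduced the wider
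class of \emph{subelliptic} manifolds, on which finitely many
sprays together reach all tangent directions. By the theorems of
Gromov and Forstneri\v c,
\[
  \text{elliptic}\ \Longrightarrow\ \text{subelliptic}\
  \Longrightarrow\ \text{Oka}.
\]

\subsection{Gromov's question}
Gromov observed that a Stein Oka manifold is elliptic, and asked
whether the Stein assumption can be dropped~\cite[\S3.2]{Gr89}.
The first counterexamples were found by Kusakabe~\cite{Ku20,Ku24}.
They are complements of compact sets in $\C^n$ and in similar
Stein manifolds, of dimension $n\ge3$. Their failure to be
subelliptic comes from a Hartogs theorem for sprays, due to
Andrist, Shcherbina and Wold~\cite{ASW}. This argument fills in a
hole of the manifold, so it says nothing about compact manifolds.

In the compact case the evidence pointed the other way:
Forstneri\v c and L\'arusson~\cite{FL25} proved that every
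projective Oka manifold is elliptic. Their sprays are defined on
sums of negative line bundles, and their work leaves open the
question whether \emph{every compact Oka manifold is elliptic}. In
this paper we answer it. For K\"ahler manifolds with finite
fundamental group we show that projectivity is also necessary.

\subsection{Gauss maps on non-algebraic manifolds}
Our argument resembles the one by which Panov, Ustinovskiy and
Verbitsky describe the subvarieties of a generic moment-angle
manifold~\cite[Theorem~4.18]{PUV}. An exact transverse K\"ahler
form forces a subvariety $Y$ to have tangent directions along a
canonical foliation. These directions define a Gauss map from $Y$
to a Grassmannian. The target is algebraic and $Y$ is far from
being so, which makes the map constant when $Y$ is minimal. A
constant Gauss map means that $Y$ is preserved by a holomorphic
vector field, and this symmetry is too much for a proper
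subvariety meeting the open orbit. We use a similar passage from a
Gauss map to a symmetry, with a spray in place of the subvariety.
The foliation is now given by the algebraic reduction of~$X$.

The principle has earlier forms, as is pointed out in~\cite{PUV}.
It appears in Bogomolov's work on holomorphic tensors~\cite{Bo}.
Closest to our setting is a theorem of
Dumitrescu~\cite{Du01,Du11}, based on Gromov's theory of rigid
geometric structures~\cite{Gr88}: a meromorphic rigid structure
has, on a dense open set, local Killing fields which are
transitive along the fibres of the algebraic reduction. Our
Subsection~\ref{ssgauss} follows his use of jets and rational
invariants.

A conclusion on a dense open set would be of no use here, since a
blown-up torus coincides with a torus on such a set. Killing
fields of an everywhere rigid analytic structure can be continued
along all paths, by the theorems of Nomizu and
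Amores~\cite{No,Am}. These theorems do not apply to a spray, which
lives on an auxiliary bundle and whose isotropy may jump along a
divisor. The main new point is that symmetries of sprays
nevertheless extend across such divisors
(Proposition~\ref{extend}).

\subsection{Compact elliptic manifolds and their geometry}
By a \emph{local system of vector fields} on $X$ we mean a locally
constant sheaf of finite-dimensional complex vector spaces which
is a subsheaf of the sheaf of holomorphic vector fields. We denote
by $a(X)$ the algebraic dimension of~$X$. Our basic result does
not need a K\"ahler assumption, and it uses the sprays only near
the zero section.

\begingroup
\def\thetheorem{\ref{main}}
\begin{theorem}
Let $X$ be a compact complex manifold of dimension~$n$ with a
dominating family of local sprays, for example a subelliptic one.
Then $X$ has a local system of vector fields $\g$ which annihilate
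all meromorphic functions of~$X$ and span a subspace of dimension
$n-a(X)$ in the tangent space at a general point.
\end{theorem}
\addtocounter{theorem}{-1}
\endgroup

In the K\"ahler case we contract holomorphic $2$-forms with these
vector fields, and obtain a converse to the theorem of
Forstneri\v c and L\'arusson:

\begingroup
\def\thetheorem{\ref{finitepi}}
\begin{theorem}
For a compact K\"ahler manifold $X$ with finite fundamental group,
the following conditions are equivalent:
\begin{itemize}
\item[(a)] $X$ is elliptic;
\item[(b)] $X$ is subelliptic;
\item[(c)] $X$ is projective and Oka.
\end{itemize}
\end{theorem}
\addtocounter{theorem}{-1}
\endgroup

Here (c)$\Rightarrow$(a) is the result of~\cite{FL25}, and our
contribution is that (b) implies projectivity. In particular, no
non-projective K3 surface or irreducible hyperk\"ahler manifold is
subelliptic. For an arbitrary fundamental group, tori account for
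all failure of algebraicity:

\begingroup
\def\thetheorem{\ref{kahler}}
\begin{theorem}
Let $X$ be a subelliptic compact K\"ahler manifold. Then there are
a finite unramified covering $X'\to X$ and a modification
$\widehat X\to X'$ such that $\widehat X\to\Alb(X')$ is a
projective morphism. The manifold $X$ is projective if and only if
the torus $\Alb(X')$ is projective.
\end{theorem}
\addtocounter{theorem}{-1}
\endgroup

The compact case of Gromov's question is answered by very simple
manifolds:

\begingroup
\def\thetheorem{\ref{torus}}
\begin{theorem}
Let $X$ be the blow-up of a compact complex torus $T$ of dimension
$n\ge2$ in a nonempty finite set. Then $X$ is a compact K\"ahler
Oka manifold. It is elliptic if $T$ is projective, and it is not
subelliptic otherwise.
\end{theorem}
\addtocounter{theorem}{-1}
\endgroup

It follows that ellipticity is neither open nor closed in families
of compact K\"ahler manifolds (Corollary~\ref{deform}). We also
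show that tori are the only non-projective subelliptic compact
K\"ahler surfaces (Corollary~\ref{surfaces}). Blow-ups of
moment-angle manifolds provide simply connected compact Oka
manifolds which are not subelliptic (Theorem~\ref{mam}).

\smallskip

In Section~2 we write down the equation for infinitesimal
symmetries of a spray. In Section~3 we show that its formal
solutions converge, that its local solutions can be continued
along all paths, and that the Gauss map supplies enough of them.
Section~4 contains the applications to K\"ahler manifolds and the
examples.

\section{Basic constructions}
All manifolds are connected, vector fields are holomorphic unless
they are called formal, and $n=\dim_\C X$.

\begin{definition}
A \emph{local spray} on $X$ is a holomorphic vector bundle
$E\to X$ with a holomorphic map $s$ from a neighbourhood of the
zero section to~$X$, such that $s(0_x)=x$ for all $x\in X$. It is
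a \emph{spray} if $s$ is defined on all of~$E$. A finite family
$(E_j,s_j)$, $j=1,\ldots,N$, of local sprays is \emph{dominating}
if
\begin{equation}\label{domin}
  \sum_{j=1}^N (ds_j)_{0_x}(E_{j,x})=T_xX
  \quad\text{for every }x\in X.
\end{equation}
The manifold $X$ is \emph{subelliptic} if it has a dominating
family of sprays, and \emph{elliptic} if it has one with $N=1$.
\end{definition}

\begin{construction}[The symmetry equation]
Let $(E,s)$ be a local spray of rank~$r$. Choose a connected
coordinate chart $U\subset\C^n$ over which $E$ is trivialised.
Near $U\times\{0\}$ the spray is a $\C^n$-valued holomorphic
function $s(x,v)$, where $v\in\C^r$, and $s(x,0)=x$.

An infinitesimal automorphism of the vector bundle $E$ is a vector
field of the form $(\xi(x),A(x)v)$, where $\xi$ is a vector field
on the base and $A$ is a holomorphic function with values
in~$\mathfrak{gl}_r$. The map $s$ sends this vector field to $\xi$
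if and only if
\begin{equation}\label{symm}
  \xi\bigl(s(x,v)\bigr)
  =\partial_xs(x,v)\,\xi(x)+\partial_vs(x,v)\,A(x)v.
\end{equation}
We regard both sides as power series in~$v$. Define
\[
  L_x\colon\mathfrak{gl}_r\to\C[[v]]^n,\quad
  L_xA=\partial_vs(x,v)\,Av,
\]
and
\[
  (S\xi)(x)=\xi\bigl(s(x,v)\bigr)-\partial_xs(x,v)\,\xi(x)
  \in\C[[v]]^n .
\]
Then \eqref{symm} reads $S\xi=LA$. Since $s(x,0)=x$, each Taylor
coefficient of $S\xi$ in $v$ is obtained from $\xi$ by a linear
differential operator with holomorphic coefficients on~$U$.

The kernel of $L_x$ consists of the linear vector fields on $E_x$
annihilated by $ds$ near the origin. Hence the rank of $L_x$ does
not depend on the chart or on the trivialisation. Let $\rho$ be
its maximum over~$X$. We call $x$ \emph{regular} if the rank of
$L_x$ is~$\rho$. The remaining points form a nowhere dense
analytic subset, given by the vanishing of minors.
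\end{construction}

\begin{definition}
A vector field $\xi$ on an open subset of $X$ is a \emph{symmetry}
of $(E,s)$ if equation~\eqref{symm} has a holomorphic solution $A$
near each regular point of this subset. It is a symmetry of a
family of local sprays if it is a symmetry of each member.
\end{definition}

Symmetries form a sheaf of vector spaces. We impose no condition
at the non-regular points, where $A$ may have poles. The next
lemma eliminates $A$ from the equation.

\begin{lemma}\label{elim}
There are a holomorphic function $\delta\not\equiv0$ on $U$ and a
linear differential operator $R$ of finite order, from vector
fields to $\mathfrak{gl}_r$-valued functions, such that $\delta R$
has holomorphic coefficients on $U$ and the equation
\begin{equation}\label{symm2}
  \xi\bigl(s(x,v)\bigr)
  =\partial_xs(x,v)\,\xi(x)+\partial_vs(x,v)\,(R\xi)(x)\,v
\end{equation}
has the following properties.
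\begin{itemize}
\item[(a)] A vector field on an open subset of $U$ is a symmetry
of $(E,s)$ if and only if it satisfies~\eqref{symm2} wherever
$\delta\ne0$.
\item[(b)] If $\delta(x_0)\ne0$ and formal power series $\xi$, $A$
at $x_0$ satisfy~\eqref{symm}, then $\xi$ satisfies~\eqref{symm2}.
\end{itemize}
In particular, any analytic continuation of a symmetry is a
symmetry.
\end{lemma}
\begin{proof}
Choose a $\rho$-dimensional subspace
$\mathfrak a\subset\mathfrak{gl}_r$ and a collection of $\rho$
Taylor coefficients $\lambda\colon\C[[v]]^n\to\C^\rho$ such that
$\delta(x)=\det(\lambda L_x|_{\mathfrak a})$ is not identically
zero. Set
\[
  (R\xi)(x)=(\lambda L_x|_{\mathfrak a})^{-1}\lambda\,(S\xi)(x).
\]
Where $\delta\ne0$, the image of $L_x$ is $L_x(\mathfrak a)$, and
therefore
\[
  L_x=L_x\,(\lambda L_x|_{\mathfrak a})^{-1}\lambda L_x .
\]
Thus $S\xi=LA$ implies $S\xi=LR\xi$, which is~\eqref{symm2}. This
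holds for holomorphic and for formal solutions, and proves (b) and
the ``only if'' part of~(a).

Conversely, assume that $(S\xi)(x)$ lies in the image of $L_x$
wherever $\delta\ne0$. Near a given regular point, choose another
pair $(\mathfrak a',\lambda')$ whose determinant does not vanish
there, and let $R'$ be the corresponding operator. Then
$S\xi=LR'\xi$ on a dense subset of a neighbourhood of this point,
and so on the whole neighbourhood. Hence $A=R'\xi$ is a
holomorphic solution of~\eqref{symm}.

The last assertion follows from the identity theorem, applied to
each Taylor coefficient of~\eqref{symm2} multiplied by~$\delta$.
\end{proof}

\begin{construction}[The foliation $\cF$]\label{foli}
Let $X$ be compact, set $a=a(X)$, and fix a transcendence basis
$f_1,\ldots,f_a$ of its field of meromorphic functions. Meromorphic
functions on $X$ are algebraically independent if and only if
their differentials are linearly independent at a general
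point~\cite[\S3]{Ue}. Hence
\[
  T_x\cF=\Ker df_1\cap\cdots\cap\Ker df_a\subset T_xX
\]
defines a foliation $\cF$ of dimension $n-a$ outside a nowhere
dense analytic subset. The differential of any meromorphic
function vanishes on $T_x\cF$ wherever both are defined. The
general leaves of $\cF$ are open subsets of the fibres of the
algebraic reduction of~$X$.
\end{construction}

\section{Symmetries of sprays}
In this section $X$ carries a dominating family of local sprays
$(E_j,s_j)$, $j=1,\ldots,N$, and a symmetry means a symmetry of
this family. In a chart $U$ over which all the $E_j$ are
trivialised, we write $\delta_j$ and $R_j$ for the data of
Lemma~\ref{elim} corresponding to~$s_j$.

\subsection{Formal symmetries}

\begin{proposition}\label{finite}
Let $x_0\in U$ be a point at which no $\delta_j$ vanishes. There
is an integer $k_0$ such that every formal vector field $\xi$ at
$x_0$ which satisfies~\eqref{symm2} for all the $s_j$ is
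convergent and is determined by its $k_0$-jet.
\end{proposition}
\begin{proof}
Write $\mathbf v=(v_1,\ldots,v_N)$, and compose the sprays:
\[
  c_0(x,\mathbf v)=x,\qquad
  c_j(x,\mathbf v)=s_j\bigl(c_{j-1}(x,\mathbf v),v_j\bigr).
\]
We claim that $\xi\circ c_j=P_j\xi$, where $P_j$ is a linear
differential operator in $x$ of finite order, independent
of~$\xi$, whose coefficients are holomorphic in $(x,\mathbf v)$
near~$(x_0,0)$.

This is clear for $j=0$; assume it for $j-1$. The matrix
$\partial_xc_{j-1}$ is invertible near $(x_0,0)$. By the chain
rule, for every multi-index $\beta$ the series
$(\partial^\beta\xi)\circ c_{j-1}$ is a linear combination, with
holomorphic coefficients, of finitely many $x$-derivatives of
$\xi\circ c_{j-1}=P_{j-1}\xi$. Now substitute $c_{j-1}$ for $x$ in
equation~\eqref{symm2} for~$s_j$. The left hand side becomes
$\xi\circ c_j$. The right hand side involves finitely many of the
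$(\partial^\beta\xi)\circ c_{j-1}$, with coefficients which are
holomorphic because $\delta_j(x_0)\ne0$. This proves the claim.

Let $k_0$ be the order of $P_N$, and put $x=x_0$. We obtain that
$\xi(c_N(x_0,\mathbf v))$ is a convergent series in $\mathbf v$
which depends only on the $k_0$-jet of $\xi$ at~$x_0$.
By~\eqref{domin}, the map $\mathbf v\mapsto c_N(x_0,\mathbf v)$ is
a submersion at the origin. Composing with a local section of it,
we recover~$\xi$.
\end{proof}

\subsection{Extension of symmetries}
The right hand side of~\eqref{symm2} involves $\xi$ only at the
point~$x$, while the left hand side is the value of $\xi$ at the
displaced point $s(x,v)$. The equation can therefore be used to
enlarge the domain of~$\xi$. It is essential here
that~\eqref{domin} holds at all points, including the non-regular
ones.

\begin{proposition}\label{extend}
The sheaf of symmetries is a local system of vector fields on~$X$.
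\end{proposition}
\begin{proof}
Let $B$ be an open Euclidean ball with centre $x_0$ and
$\overline B\subset U$, and let $\xi$ be a symmetry on~$B$. We
first show that $\xi$ extends to a neighbourhood of~$\overline B$.

Choose $\varepsilon>0$ so that each $s_j(x,v)$ is defined and lies
in $U$ for $x$ near $\overline B$ and $v$ in the ball
$\Delta_j=\{|v|<\varepsilon\}$. Let $F_j(x,v)$ be the right hand
side of~\eqref{symm2} for~$s_j$. It is meromorphic on
$B\times\Delta_j$, and $\delta_jF_j$ is holomorphic. So the polar
set of $F_j$ is a union of sets $D\times\Delta_j$, where $D$ is an
irreducible component of $\{\delta_j=0\}\cap B$. Every such set
meets $B\times\{0\}$. But near $B\times\{0\}$ we have
$F_j=\xi\circ s_j$, which is holomorphic. Therefore $F_j$ is
holomorphic on $B\times\Delta_j$.

Take $y\in\partial B$. By~\eqref{domin}, there are $j$ and $v$
such that the vector $\partial_vs_j(y,0)v$ points strictly out
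of~$B$. As $t\to0$, the maps $\varphi_t=s_j(\,\cdot\,,tv)$ tend to
the identity, with all derivatives, on a neighbourhood
of~$\overline B$. For small $t>0$, the map $\varphi_t$ is thus a
biholomorphism of $B$ onto a convex domain~$B_y$. This domain
contains~$y$, because
\[
  \varphi_t^{-1}(y)=y-t\,\partial_vs_j(y,0)v+O(t^2)\in B .
\]
Define a vector field on $B_y$ by
\[
  \xi_y(z)=F_j\bigl(\varphi_t^{-1}(z),tv\bigr).
\]
Let $B'$ be the ball concentric with $B$ of half the radius. The
identity $F_j=\xi\circ s_j$ holds on the product of $B'$ with a
small ball around $v=0$. Hence, if $t$ is small enough, then
$\xi_y=\xi$ on $\varphi_t(B')$, which is a neighbourhood of~$x_0$.

The domains $B$ and $B_y$, $y\in\partial B$, are convex and
contain~$x_0$, so their pairwise intersections are connected and
contain~$x_0$. It follows that $\xi$ and the $\xi_y$ patch into a
vector field on a neighbourhood of~$\overline B$. It is a symmetry
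by Lemma~\ref{elim}.

Consequently, a germ of a symmetry at any point $x_0\in U$ extends
to every ball in $U$ centred at~$x_0$. If $U$ is the ball of
radius~$3$, then every germ at a point of the concentric unit ball
extends, uniquely, to that unit ball. So the sheaf of symmetries
is locally constant. One of its stalks is finite-dimensional by
Proposition~\ref{finite}, and then all of them are.
\end{proof}

\subsection{The Gauss map}\label{ssgauss}
From now on $X$ is compact, and $f_1,\ldots,f_a$ and $\cF$ are as
in Construction~\ref{foli}.

\begin{construction}[Gauss map of order $k$]
Consider the data $(\psi,e_1,\ldots,e_N)$, where
$\psi\colon(\C^n,0)\to X$ is a germ of a local biholomorphism and
$e_j$ is a frame of~$\psi^*E_j$. For $k\ge1$, the $k$-jets at the
origin of such data form a holomorphic principal bundle
$Q_k\to X$. Its structure group $G_k$ consists of the $k$-jets of
changes of coordinates fixing the origin and of changes of frames.
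It is a connected linear algebraic group.

Each choice of the data gives local expressions for the sprays and
the functions:
\begin{equation}\label{express}
  (x,v)\mapsto\psi^{-1}\bigl(s_j(e_j(x)v)\bigr),\qquad
  x\mapsto f_i(\psi(x)).
\end{equation}
Their $k$-jets at the origin depend only on the $k$-jet of the
data. We obtain the \emph{Gauss map}
\[
  \Phi_k\colon Q_k\dashrightarrow J_k
\]
to a finite-dimensional affine space of jets, on which $G_k$ acts
algebraically. The map $\Phi_k$ is equivariant. Its components are
meromorphic functions, holomorphic away from the poles of
the~$f_i$.

Let $q\in Q_k$ be the jet of a given chart and given frames. A
tangent vector at $q$ is the velocity of a family
$\psi_t=\mathrm{id}+t\xi$, $e_{j,t}=1+tA_j$. In this way $T_qQ_k$
is identified with the space of $k$-jets of tuples
$(\xi,A_1,\ldots,A_N)$, and the projection to $TX$ is the value
of~$\xi$. By differentiating~\eqref{express} we see that $d\Phi_k$
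sends this vector to the $k$-jets of
\begin{equation}\label{dphi}
  \partial_xs_j\cdot\xi+\partial_vs_j\cdot A_jv-\xi\circ s_j
  \qquad\text{and}\qquad df_i(\xi).
\end{equation}
\end{construction}

\begin{proposition}\label{gauss}
There is a dense set of points $x\in X$ with the following
property. For every $w\in T_x\cF$ there are formal power series
$\xi,A_1,\ldots,A_N$ at $x$ such that $\xi(x)=w$ and all the
expressions~\eqref{dphi} vanish.
\end{proposition}
\begin{proof}
Fix $k$, and let $Y\subset J_k$ be the Zariski closure of the
image of~$\Phi_k$. It is $G_k$-invariant, and it is irreducible
because $Q_k$ is connected. By Rosenlicht's theorem~\cite{Ro},
finitely many invariant rational functions $h_1,\ldots,h_m$
separate the general orbits in~$Y$. By generic smoothness, there
is a smooth invariant dense Zariski open subset $Y^\circ\subset Y$
on which the $h_i$ are regular and the common kernel of the $dh_i$
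is the tangent space to the orbit.

The functions $h_i\circ\Phi_k$ are meromorphic and
$G_k$-invariant, so they descend to meromorphic functions on~$X$.
Let $X_k\subset X$ be the dense open set of points at which $\cF$
is defined and over which $\Phi_k$ is holomorphic with values
in~$Y^\circ$. Take $x\in X_k$, a point $q\in Q_k$ over it, and a
lift $\widetilde w\in T_qQ_k$ of $w\in T_x\cF$. Meromorphic
functions are constant along~$\cF$, so $d\Phi_k(\widetilde w)$ is
annihilated by all the $dh_i$, and is tangent to the orbit. By
equivariance, we can change $\widetilde w$ by a vertical vector so
that $d\Phi_k(\widetilde w)=0$.

The intersection of all the $X_k$ is dense by the Baire theorem.
Let $x$ belong to it, and fix a chart and frames at~$x$. Denote by
$W_k$ the set of $k$-jets of tuples $(\xi,A_1,\ldots,A_N)$ with
$\xi(x)=w$ for which the expressions~\eqref{dphi} have zero
$k$-jets. We have shown that each $W_k$ is a nonempty
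finite-dimensional affine space. For fixed~$k$, the images of the
truncation maps $W_l\to W_k$, $l\ge k$, form a decreasing sequence
of nonempty affine subspaces, which must stabilise. The stable
images map onto one another, so the inverse limit of the $W_k$ is
nonempty. Any of its elements is the required formal solution.
\end{proof}

\begin{theorem}\label{main}
Let $X$ be a compact complex manifold of dimension~$n$ with a
dominating family of local sprays, for example a subelliptic one.
Then $X$ has a local system of vector fields $\g$ which annihilate
all meromorphic functions of~$X$ and span a subspace of dimension
$n-a(X)$ in the tangent space at a general point.
\end{theorem}
\begin{proof}
Let $\g$ be the sheaf of symmetries which annihilate
$f_1,\ldots,f_a$. This extra condition is preserved by analytic
continuation, so $\g$ is a local system by
Proposition~\ref{extend}. Its sections are tangent to~$\cF$, and
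hence annihilate all meromorphic functions.

Choose a point $x\in U$ as in Proposition~\ref{gauss} at which no
$\delta_j$ vanishes. Given $w\in T_x\cF$, that proposition
provides a formal vector field $\xi$ with $\xi(x)=w$. It
satisfies~\eqref{symm2} for all the sprays by
Lemma~\ref{elim}~(b), converges by Proposition~\ref{finite}, and
is a germ of a section of $\g$ by Lemma~\ref{elim}~(a). Thus $\g$
spans $T_x\cF$ at this point. It therefore spans $T\cF$ outside a
nowhere dense analytic subset.
\end{proof}

\begin{corollary}\label{simply}
Let $X$ be a simply connected compact subelliptic manifold. Then
the global vector fields on $X$ span a subspace of dimension at
least $n-a(X)$ at a general point. In particular, $X$ is Moishezon
if it has no nonzero vector fields, and its automorphism group has
an open orbit if $a(X)=0$.
\end{corollary}
\begin{proof}
A local system on a simply connected manifold is constant.
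\end{proof}

\section{Projectivity and non-elliptic Oka manifolds}

\subsection{A projectivity criterion}
We need a relative form of Kodaira's theorem that a compact
K\"ahler manifold without holomorphic $2$-forms is projective.
Statements of this type are known from the work of Campana, Fujiki
and Claudon--H\"oring~\cite{Ca81,Fu,CH}; we include a proof of the
one we use.

\begin{proposition}\label{crit}
Let $X$ be a compact K\"ahler manifold, $\alpha\colon X\to T$ a
holomorphic map to a compact complex torus, possibly a point, and
$f_1,\ldots,f_a$ meromorphic functions on~$X$. Assume that, on a
dense open subset, $\iota_w\sigma=0$ for every holomorphic
$2$-form $\sigma$ on $X$ and every tangent vector $w$ annihilated
by $d\alpha,df_1,\ldots,df_a$. Then there is a modification
$\widehat X\to X$ such that $\widehat X\to T$ is a projective
morphism. If $T$ is projective, then so is~$X$.
\end{proposition}
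\begin{proof}
Resolve the indeterminacy of
$(\alpha,f_1,\ldots,f_a)\colon X\dashrightarrow T\times(\C P^1)^a$,
take the Stein factorisation, resolve the singularities of its
middle term, and blow up the source again. We obtain holomorphic
maps of compact K\"ahler manifolds
\[
  \widehat X\stackrel g\longrightarrow W\longrightarrow
  T\times(\C P^1)^a,
\]
where $g$ is surjective with connected fibres, and the second map
is projective and generically finite onto its image. In
particular, there are a line bundle $M$ on $W$ and a K\"ahler
class $\theta$ on $T$ such that $c_1(M)+\theta$ is a K\"ahler
class on~$W$. (We omit the pullback sign for~$\theta$.) Let
$\omega$ be a K\"ahler form on $\widehat X$, and let $d$ be the
dimension of a general fibre of~$g$.

A holomorphic $2$-form $\sigma$ on $\widehat X$ is closed and is
the pullback of a form on~$X$. By the assumption, it is
annihilated by the tangent vectors to the smooth fibres of~$g$.
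Hence $\sigma=g^*\tau$ over the set of regular values of~$g$. On
this set $\tau$ is a constant multiple of the direct image
$g_*(\sigma\wedge\omega^d)$. The latter is a closed current of
type $(2,0)$ on~$W$, that is, a holomorphic form. Therefore
$H^{2,0}(\widehat X)=g^*H^{2,0}(W)$.

Choose a rational class $\eta$ close to~$[\omega]$. Then
$\eta=\kappa+g^*\gamma$, where $\kappa$ is a K\"ahler class and
$\gamma$ is a real class of type $(2,0)+(0,2)$. The number
$c=g_*(\eta^d)=g_*(\kappa^d)$ is rational and positive, and the
projection formula gives
\[
  g_*(\eta^{d+1})=g_*(\kappa^{d+1})+(d+1)\,c\,\gamma .
\]
It follows that the class
\[
  \eta'=\eta-\frac{g^*g_*(\eta^{d+1})}{(d+1)c}
  =\kappa-\frac{g^*g_*(\kappa^{d+1})}{(d+1)c}
\]
is rational and of type $(1,1)$. For a large integer $m$, the
class $\eta'+m\,g^*c_1(M)+m\theta$ is the sum of $\kappa$ and the
pullback of a K\"ahler class on~$W$, so it is K\"ahler. Hence a
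multiple of $\eta'+m\,g^*c_1(M)$ is the Chern class of a line
bundle which is relatively ample over~$T$.

If $T$ is projective, then so is $\widehat X$. In this case $X$ is
Moishezon and K\"ahler, and is projective by Moishezon's theorem.
\end{proof}

\subsection{The case of finite fundamental group}

\begin{theorem}\label{finitepi}
For a compact K\"ahler manifold $X$ with finite fundamental group,
the following conditions are equivalent:
\begin{itemize}
\item[(a)] $X$ is elliptic;
\item[(b)] $X$ is subelliptic;
\item[(c)] $X$ is projective and Oka.
\end{itemize}
\end{theorem}
\begin{proof}
Clearly (a) implies (b). Subelliptic manifolds are
Oka~\cite{Fo02}, and projective Oka manifolds are
elliptic~\cite{FL25}. It remains to show that (b) implies
projectivity.

Pull back the functions $f_i$ and the local system $\g$ of
Theorem~\ref{main} to the universal covering~$X'$, which is
compact and K\"ahler. There $\g$ consists of global vector fields,
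which span the common kernel of the $df_i$ at a general point. For
such a field $\xi$ and a holomorphic $2$-form $\sigma$, the
holomorphic $1$-form $\iota_\xi\sigma$ vanishes, since
$b_1(X')=0$. Proposition~\ref{crit}, with $T$ a point, shows that
$X'$ is projective. Hence so is its finite quotient~$X$.
\end{proof}

\begin{remark}
The proof of projectivity used only Theorem~\ref{main}. Thus a
non-projective compact K\"ahler manifold with finite fundamental
group does not even have a dominating family of local sprays.
\end{remark}

\subsection{General K\"ahler manifolds}
When the fundamental group is infinite, we have to control the
monodromy of~$\g$. A manifold $X$ is \emph{dominable} if there is
a holomorphic map $\C^n\to X$ of rank $n$ at some point. Oka
manifolds are dominable~\cite[Chapter~7]{Fo17}, and so are their
unramified coverings. We use the following consequence of
Campana's theory of special manifolds; for its second part see
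also~\cite{CCE}.

\begin{theorem}[{\cite[Proposition~5.3, Theorem~7.8,
Corollary~8.11]{Ca04}}]\label{campana}
Let $X$ be a dominable compact K\"ahler manifold. Then the
Albanese map of $X$ is surjective with connected fibres, and the
image of any homomorphism $\pi_1(X)\to\mathrm{GL}_r(\C)$ has an
abelian subgroup of finite index.
\end{theorem}

In particular, $b_1\le2n$ for all finite unramified coverings of
such a manifold.

\begin{lemma}\label{pullback}
Let $X$ be a dominable compact K\"ahler manifold whose first Betti
number does not increase in finite unramified coverings. Let
$\alpha\colon X\to T$ be its Albanese map, and let $V$ be the
holomorphic vector bundle on $T$ associated with a linear
representation of~$\pi_1(T)$. Then the pullback maps
\[
  H^0(T,\Omega^1_T\otimes V)\to H^0(X,\Omega^1_X\otimes\alpha^*V),
  \qquad H^1(T,V)\to H^1(X,\alpha^*V)
\]
are surjective.
\end{lemma}
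\begin{proof}
We first check that $H^1(X,\C_\chi)=0$ for every nontrivial
character $\chi$ of~$\pi_1(X)$. If $\chi$ has finite order, a
nonzero class would increase $b_1$ in the corresponding cyclic
covering. If $\chi$ has infinite order, a nonzero class defines an
action of $\pi_1(X)$ on $\C$ by affine maps, with linear
part~$\chi$ and without a common fixed point. By
Theorem~\ref{campana}, the image has a normal abelian subgroup of
finite index. This subgroup contains a map whose linear part is
not~$1$, so it has exactly one common fixed point. By normality
the whole image fixes this point, a contradiction.

Let $V$ have rank one. As a holomorphic bundle it is then
associated with a unitary character~$\chi$, and
\[
  H^1(X,\C_\chi)\cong
  H^0(X,\Omega^1_X\otimes\alpha^*V)\oplus H^1(X,\alpha^*V).
\]
Since $\pi_1(X)\to\pi_1(T)$ is onto, both summands vanish when
$\chi$ is nontrivial. When $\chi$ is trivial, the assertion
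follows from the definition of the Albanese torus.

Next, the maps
$\alpha^*\colon H^q(T,\Omega^p_T\otimes V)\to
H^q(X,\Omega^p_X\otimes\alpha^*V)$
are injective for all $p$, $q$ and~$V$ (compare~\cite{We}).
Indeed, let $\omega$ be a K\"ahler form and $d=n-\dim T$. If we
compute Dolbeault cohomology by currents, then a constant multiple
of $u\mapsto\alpha_*(\omega^d\wedge u)$ is a left inverse
of~$\alpha^*$.

Now argue by induction on the rank. The group $\pi_1(T)$ is
abelian, so a bundle $V$ of rank $>1$ fits into an exact sequence
$0\to V'\to V\to V''\to0$ of bundles of the same kind, with $V'$
and $V''$ of smaller rank. Let $(p,q)$ be $(1,0)$ or $(0,1)$, and
compare the long exact sequences on $T$ and on~$X$. The map
$\alpha^*$ is surjective on $H^q$ for $V'$ and~$V''$, and is
injective on $H^{q+1}$ for~$V'$. By the four lemma it is
surjective on $H^q$ for~$V$.
\end{proof}

\begin{theorem}\label{kahler}
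Let $X$ be a subelliptic compact K\"ahler manifold. Then there are
a finite unramified covering $X'\to X$ and a modification
$\widehat X\to X'$ such that $\widehat X\to\Alb(X')$ is a
projective morphism. The manifold $X$ is projective if and only if
the torus $\Alb(X')$ is projective.
\end{theorem}
\begin{proof}
Let $\g$ be the local system of Theorem~\ref{main}. By
Theorem~\ref{campana}, we can choose $X'$ so that $b_1(X')$ is
maximal and the monodromy group of the pullback of $\g$ is free
abelian. We keep the notation $\g$, $f_i$, $\cF$ for the pullbacks
to~$X'$. Let $\alpha\colon X'\to T$ be the Albanese map. The
monodromy factors through $\pi_1(T)$, so $\g$ is, as an abstract
local system, the pullback of a local system on~$T$. Let $V$ be
the holomorphic bundle associated with the dual local system. The
inclusion of $\g$ in the tangent sheaf defines a holomorphic
section $\Xi$ of $TX'\otimes\alpha^*V$.

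Let $\omega$ be a K\"ahler form and $\sigma$ a holomorphic
$2$-form on~$X'$. Then $\iota_\Xi\sigma$ is a holomorphic $1$-form
and $\iota_\Xi\omega$ is a $\bar\partial$-closed $(0,1)$-form,
both with values in $\alpha^*V$. By Lemma~\ref{pullback},
\begin{equation}\label{contr}
  \iota_\Xi\sigma=\alpha^*\beta,\qquad
  \iota_\Xi\omega=\alpha^*\gamma+\bar\partial u
\end{equation}
for some $V$-valued $1$-forms $\beta$, $\gamma$ on $T$ and a
smooth section $u$ of~$\alpha^*V$.

We verify the assumption of Proposition~\ref{crit}. Let $x\in X'$
be a point such that $t=\alpha(x)$ is a regular value and $\g$
spans~$T_x\cF$. Take $w\in T_x\cF\cap\Ker d\alpha$. The local
system $\g$ is constant on a neighbourhood of the fibre
$F=\alpha^{-1}(t)$, so there is a section $\xi$ of $\g$ on this
neighbourhood with $\xi(x)=w$. The vector-valued holomorphic
function $d\alpha(\xi)$ is constant on the compact connected
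manifold $F$ and vanishes at~$x$. Hence $\xi$ is tangent to~$F$.

By the second identity in~\eqref{contr}, the restriction of
$\iota_\xi\omega$ to $F$ is $\bar\partial$-exact. A vector field
with this property on a compact K\"ahler manifold has a zero
(see~\cite[Theorem~1]{LS}), so $\xi(y)=0$ for some $y\in F$. By
the first identity in~\eqref{contr}, we have
$\iota_\xi\sigma=\alpha^*\beta_\xi$ for a $1$-form $\beta_\xi$
defined near~$t$. Since $\alpha$ is a submersion at~$y$, it
follows that $\beta_\xi$ vanishes at~$t$. Evaluating at~$x$, we
obtain $\iota_w\sigma=0$.

Proposition~\ref{crit} now gives the modification $\widehat X$. It
also shows that $X'$, and hence~$X$, is projective when $T$ is.
Conversely, if $X$ is projective, then so are $X'$ and its
Albanese torus.
\end{proof}

\subsection{Blow-ups of tori}
A closed discrete subset of $\C^n$, $n\ge2$, is \emph{tame} if an
automorphism of $\C^n$ maps it into $\Z\times\{0\}$. The Oka
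property of our examples comes from the following known facts.
\begin{itemize}
\item[(O1)] A manifold is Oka if an unramified covering of it is
Oka \cite[\S5.6]{Fo17}.
\item[(O2)] The blow-up of $\C^n$ in a tame discrete set is Oka.
So is the blow-up of a compact complex torus in a finite set
\cite[\S6.4]{Fo17}; this rests on the tameness of lattices, which
goes back to Buzzard and Lu~\cite{BL}.
\item[(O3)] A subset of $\C^k\times\C^l$, $k,l\ge1$, is tame if
its projection to $\C^l$ has finite fibres and closed discrete
image \cite[Theorem~3.9]{RR}.
\item[(O4)] A manifold is Oka if it is covered by Oka open subsets
whose complements are analytic \cite[Theorem~1.4]{Ku21}.
\end{itemize}

By the \emph{centre} of a modification we mean the set of points
whose fibres have positive dimension.

\begin{lemma}\label{nofields}
Let $\mu\colon X\to T$ be a modification of a compact complex
torus, with $X$ smooth. If the centre of $\mu$ has an isolated
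point, then every local system of vector fields on $X$ is zero.
\end{lemma}
\begin{proof}
Write $T=\C^n/\Lambda$. Then $\pi_1(X)=\Lambda$, and the universal
covering of $X$ is a modification
$\widetilde\mu\colon\widetilde X\to\C^n$. A nonzero local system
gives a finite-dimensional $\Lambda$-invariant space of vector
fields on~$\widetilde X$, which contains a common
eigenvector~$\xi\ne0$. The function $d\widetilde\mu(\xi)$ descends
to a vector field $\zeta\not\equiv0$ on~$\C^n$, whose components
are sections of a flat line bundle on~$T$. The divisor of a
nonzero component is homologous to zero over~$\R$. Its volume with
respect to a K\"ahler form is then zero by the Stokes formula, so
the divisor is empty. Thus $\zeta$ has no zeros.

Let $p$ be an isolated point of the centre of~$\widetilde\mu$. For
small time~$t$, the flow of $\xi$ embeds the compact fibre over
$p$ in the fibre over $\exp(t\zeta)p$. Hence $\exp(t\zeta)p$
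belongs to the centre, and is equal to~$p$. This gives
$\zeta(p)=0$, a contradiction.
\end{proof}

\begin{theorem}\label{torus}
Let $X$ be the blow-up of a compact complex torus $T$ of dimension
$n\ge2$ in a nonempty finite set. Then $X$ is a compact K\"ahler
Oka manifold. It is elliptic if $T$ is projective, and it is not
subelliptic otherwise.
\end{theorem}
\begin{proof}
The manifold $X$ is K\"ahler, and it is Oka by~(O2). If $T$ is
projective, then so is~$X$, and $X$ is elliptic by~\cite{FL25}.
Otherwise $a(X)=a(T)<n$. If $X$ were subelliptic, the local system
of Theorem~\ref{main} would be nonzero, contrary to
Lemma~\ref{nofields}.
\end{proof}

\begin{corollary}\label{deform}
In every dimension $n\ge2$, ellipticity of compact K\"ahler
manifolds is not preserved by blowing up a point, and it is
neither an open nor a closed condition in smooth families. The
same holds for subellipticity.
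\end{corollary}
\begin{proof}
Every torus is elliptic, so the first assertion follows from
Theorem~\ref{torus}. For the second, blow up the zero section of
the Kuranishi family of a torus. The projective members and the
non-projective members are both dense in the base.
\end{proof}

\begin{corollary}\label{surfaces}
A non-projective compact K\"ahler surface is subelliptic if and
only if it is a torus.
\end{corollary}
\begin{proof}
Let $X$ be such a surface, and assume that it is subelliptic. Take
$X'$ as in Theorem~\ref{kahler}. The torus $\Alb(X')$ is not
projective, so its dimension is at least~$2$. By
Theorem~\ref{campana}, the Albanese map of $X'$ is then a
modification, and its centre is finite. Since $a(X)<2$, the
pullback of $\g$ to $X'$ is nonzero. By Lemma~\ref{nofields} the
centre is empty, so $X'$ is a torus. A surface with a finite
unramified covering by a torus is either a torus or bielliptic,
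and bielliptic surfaces are projective~\cite{BHPV}. The converse
is clear.
\end{proof}

\subsection{Blow-ups of moment-angle manifolds}
We finish with simply connected examples.

\begin{construction}[{\cite{PU}, \cite[\S3]{PUV}}]\label{zk}
Let $\Sigma$ be a complete simplicial fan in $\R^d$, $d\ge1$,
whose rays are generated by $a_1,\ldots,a_m$. Assume that
$m-d=2\ell$ is even. Let $U(\Sigma)\subset\C^m$ be the set of
points $z$ for which the vectors $a_i$ with $z_i=0$ are the
generators of a cone of~$\Sigma$. Choose a complex subspace
$\mathfrak c\subset\C^m$ which is mapped isomorphically, by taking
real parts, onto the space of real linear relations among
the~$a_i$. The group $C=\exp\mathfrak c\cong\C^\ell$ acts on
$U(\Sigma)$ freely and properly. The quotient
$\cZ=U(\Sigma)/C$ is a compact complex manifold of dimension
$d+\ell$, called a \emph{moment-angle manifold}. (In the language
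of~\cite{PUV}, we exclude ghost vertices.)

The fan of $\C P^p\times\C P^q$, $p,q\ge1$, gives complex
structures on $S^{2p+1}\times S^{2q+1}$, including those of Calabi
and Eckmann. So every dimension $n\ge3$ occurs.
\end{construction}

\begin{theorem}\label{mam}
Let $\cZ$ be as in Construction~{\rm\ref{zk}}, and let $X$ be its
blow-up in a finite set~$S$.
\begin{itemize}
\item[(a)] The manifold $X$ is simply connected and Oka.
\item[(b)] If no nonzero vector field on $\cZ$ vanishes on~$S$,
then $X$ is not subelliptic. Such sets $S$ exist.
\end{itemize}
\end{theorem}
\begin{proof}
(a) The complement of $U(\Sigma)$ is a union of linear subspaces
of complex codimension at least~$2$, and $C$ is contractible.
Hence $\cZ$ is $2$-connected, and $X$ is simply connected.

Let $I$ be the set of indices of a maximal cone, and $J$ its
complement. The open sets
\[
  \cZ_I=\bigl(\C^I\times(\C^\times)^J\bigr)/C
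\]
cover $\cZ$ and have analytic complements. By~(O4), it is enough
to show that the blow-up of $\cZ_I$ in $S\cap\cZ_I$ is Oka.

The vectors $a_i$, $i\in I$, form a basis, so the space of
relations projects isomorphically onto~$\R^J$. Therefore
$\mathfrak c$ projects isomorphically onto a subspace
$\mathfrak c_J\subset\C^J$ with $\C^J=\mathfrak c_J\oplus i\R^J$.
Let $c\in\mathfrak c$ act on $\C^I\times\C^J$ by
$(z,w)\mapsto(e^{c_I}z,w+c_J)$. Choosing a complex complement to
$\mathfrak c_J$, we identify the quotient with
\[
  \C^I\times(\C^J/\mathfrak c_J)\cong\C^d\times\C^\ell .
\]
This is a covering of $\cZ_I$ with group $2\pi i\Z^J$, which acts
faithfully on the factor $\C^\ell$ by a lattice of translations.
The preimage of $S\cap\cZ_I$ is a finite union of orbits, so it is
tame by~(O3). Now (O2) and (O1) apply.

(b) A Moishezon manifold of positive dimension has $b_2>0$. Hence
$\cZ$ is not Moishezon, and neither is~$X$. A vector field on $X$
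descends to a vector field on $\cZ$ vanishing on~$S$, so it is
zero. By Corollary~\ref{simply}, the manifold $X$ is not
subelliptic. Finally, the space of vector fields on $\cZ$ is
finite-dimensional, so a suitable $S$ is obtained by adding points
one at a time.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Am}
A.~M. Amores, \emph{Vector fields of a finite type $G$-structure},
J. Differential Geom. \textbf{14} (1979), 1--6.

\bibitem{ASW}
R.~B. Andrist, N. Shcherbina and E.~F. Wold, \emph{The Hartogs
extension theorem for holomorphic vector bundles and sprays}, Ark.
Mat. \textbf{54} (2016), 299--319.

\bibitem{BHPV}
W. Barth, K. Hulek, C. Peters and A. Van de Ven, \emph{Compact
Complex Surfaces}, 2nd ed., Springer, Berlin, 2004.

\bibitem{Bo}
F.~A. Bogomolov, \emph{Holomorphic tensors and vector bundles on
projective varieties}, Math. USSR-Izv. \textbf{13} (1979),
499--555.

\bibitem{BL}
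G.~T. Buzzard and S.~S.~Y. Lu, \emph{Algebraic surfaces
holomorphically dominable by $\C^2$}, Invent. Math. \textbf{139}
(2000), 617--659.

\bibitem{Ca81}
F. Campana, \emph{Cor\'eduction alg\'ebrique d'un espace
analytique faiblement k\"ahl\'erien compact}, Invent. Math.
\textbf{63} (1981), 187--223.

\bibitem{Ca04}
F. Campana, \emph{Orbifolds, special varieties and classification
theory}, Ann. Inst. Fourier \textbf{54} (2004), 499--630.

\bibitem{CCE}
F. Campana, B. Claudon and P. Eyssidieux, \emph{Repr\'esentations
lin\'eaires des groupes k\"ahl\'eriens: factorisations et
conjecture de Shafarevich lin\'eaire}, Compos. Math. \textbf{151}
(2015), 351--376.

\bibitem{CH}
B. Claudon and A. H\"oring, \emph{Projectivity criteria for
K\"ahler morphisms}, preprint, 2024.

\bibitem{Du01}
S. Dumitrescu, \emph{Structures g\'eom\'etriques holomorphes sur
les vari\'et\'es complexes compactes}, Ann. Sci. \'Ecole Norm.
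Sup. (4) \textbf{34} (2001), 557--571.

\bibitem{Du11}
S. Dumitrescu, \emph{Meromorphic almost rigid geometric
structures}, in: Geometry, Rigidity, and Group Actions, Univ.
Chicago Press, Chicago, 2011, 32--58.

\bibitem{Fo02}
F. Forstneri\v c, \emph{The Oka principle for sections of
subelliptic submersions}, Math. Z. \textbf{241} (2002), 527--551.

\bibitem{Fo17}
F. Forstneri\v c, \emph{Stein Manifolds and Holomorphic Mappings},
2nd ed., Springer, Cham, 2017.

\bibitem{FL25}
F. Forstneri\v c and F. L\'arusson, \emph{Every projective Oka
manifold is elliptic}, arXiv:2502.20028.

\bibitem{Fu}
A. Fujiki, \emph{On the structure of compact complex manifolds in
$\mathcal C$}, in: Algebraic Varieties and Analytic Varieties,
Adv. Stud. Pure Math. \textbf{1}, North-Holland, Amsterdam, 1983,
231--302.

\bibitem{Gr88}
M. Gromov, \emph{Rigid transformations groups}, in: G\'eom\'etrie
diff\'erentielle (Paris, 1986), Travaux en Cours \textbf{33},
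Hermann, Paris, 1988, 65--139.

\bibitem{Gr89}
M. Gromov, \emph{Oka's principle for holomorphic sections of
elliptic bundles}, J. Amer. Math. Soc. \textbf{2} (1989),
851--897.

\bibitem{Ku20}
Y. Kusakabe, \emph{Oka complements of countable sets and
nonelliptic Oka manifolds}, Proc. Amer. Math. Soc. \textbf{148}
(2020), 1233--1238.

\bibitem{Ku21}
Y. Kusakabe, \emph{Elliptic characterization and localization of
Oka manifolds}, Indiana Univ. Math. J. \textbf{70} (2021),
1039--1054.

\bibitem{Ku24}
Y. Kusakabe, \emph{Oka properties of complements of
holomorphically convex sets}, Ann. of Math. (2) \textbf{199}
(2024), 899--917.

\bibitem{LS}
C. LeBrun and S.~R. Simanca, \emph{Extremal K\"ahler metrics and
complex deformation theory}, Geom. Funct. Anal. \textbf{4} (1994),
298--336.

\bibitem{No}
K. Nomizu, \emph{On local and global existence of Killing vector
fields}, Ann. of Math. (2) \textbf{72} (1960), 105--120.

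\bibitem{PU}
T. Panov and Yu. Ustinovsky, \emph{Complex-analytic structures on
moment-angle manifolds}, Mosc. Math. J. \textbf{12} (2012),
149--172.

\bibitem{PUV}
T. Panov, Yu. Ustinovskiy and M. Verbitsky, \emph{Complex geometry
of moment-angle manifolds}, Math. Z. \textbf{284} (2016),
309--333.

\bibitem{RR}
J.-P. Rosay and W. Rudin, \emph{Holomorphic maps from $\C^n$ to
$\C^n$}, Trans. Amer. Math. Soc. \textbf{310} (1988), 47--86.

\bibitem{Ro}
M. Rosenlicht, \emph{Some basic theorems on algebraic groups},
Amer. J. Math. \textbf{78} (1956), 401--443.

\bibitem{Ue}
K. Ueno, \emph{Classification Theory of Algebraic Varieties and
Compact Complex Spaces}, Lecture Notes in Math. \textbf{439},
Springer, Berlin, 1975.

\bibitem{We}
R.~O. Wells, Jr., \emph{Comparison of de Rham and Dolbeault
cohomology for proper surjective mappings}, Pacific J. Math.
\textbf{53} (1974), 281--300.

\end{thebibliography}

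\end{document}
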